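\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tX}{{\widetilde X}}
\newcommand{\hD}{\widehat D}
\newcommand{\hK}{\widehat K}
\newcommand{\ttau}{{\tilde\tau}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\frL}{\mathfrak{L}}
\newcommand{\frD}{\mathfrak{D}}
\newcommand{\frs}{\mathfrak{s}}
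\newcommand{\bt}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\mv}{\mathrm{mv}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\QDM}{\operatorname{QDM}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cor}[1]{\left\langle #1\right\rangle}
\newcommand{\dc}[1]{\left\langle\!\!\left\langle #1\right\rangle\!\!\right\rangle}

\begin{document}
\title[Quantum cohomology of blowups over arbitrary fields]{Quantum cohomology of blowups over arbitrary fields and for logarithmic pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Iritani's decomposition of the quantum $D$-module of a blowup to every ground field, and lift it to Chow motives. We also prove a blowup formula for stable logarithmic maps of all genera. The proofs combine a monodromy argument with a localization theorem for stacks with non-reduced stabilizers.
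\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a field $k$. Let $\varphi\colon\tX\to X$ be the blowup along a smooth connected subvariety $\imath\colon Z\hookrightarrow X$ of codimension $r\ge2$, with normal bundle $N$ and exceptional divisor $D$. Whatever the field, the Chow motive of $\tX$ is, up to Tate twists, the sum of the motive of $X$ and $r-1$ copies of the motive of $Z$. Iritani \cite{Iri} proved a quantum counterpart for $k=\C$ and singular cohomology. We remove both restrictions, and we prove a version for normal crossings pairs.

\subsection{Decomposition theorem}
Let $\sfH$ be the Chow ring $\CH^*$ or a Weil cohomology, with coefficients extended to $\C$. For a smooth projective $Y$, the virtual classes of genus-zero stable maps push forward to cycles on the powers of $Y$ in any characteristic (\S\ref{ss:chow}). They define a quantum product $\star_\tau$ on $\sfH(Y)$ and a quantum $D$-module $\QDM(Y)$, with the pairing $\int_Yf(-z)g(z)$ and the connection
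\[
\nabla_{\tau^i}=\partial_{\tau^i}+z^{-1}\phi_i\star_\tau,\quad
\nabla_{\xi Q\partial_Q}=\xi Q\partial_Q+z^{-1}\xi\star_\tau,\quad
\nabla_{z\partial_z}=z\partial_z-z^{-1}E_Y\star_\tau+\mu_Y .
\]
Here $Q$ is the Novikov variable, $\xi$ a divisor class, $E_Y$ the Euler field and $\mu_Y$ the grading operator.

Let $q$ be a variable. Let $\frs=r-1$ for even $r$ and $\frs=2(r-1)$ for odd $r$. The summands of the decomposition are indexed by
\[
I=\{0\}\cup\{\alpha:\alpha^{r-1}=-q\},\qquad F_0=X,\quad F_\alpha=Z.
\]
We weight a curve class $\beta$ of $\tX$ by $Q^{\varphi_*\beta}q^{-D\cdot\beta}$, and a class $d$ of $F_\alpha$ by $Q^{\imath_*d}\alpha^{-c_1(N)\cdot d}$.

\begin{theorem}\label{thm:A}
Let $k$ be any field. Let $\ttau=\sum\ttau^i\phi_i$ for a finite homogeneous family $\phi_i\in\sfH(\tX)$. There exist $\varsigma_a\in\sfH(F_a)[q^{\pm1/(r-1)}][\![Q,\ttau]\!]$, $a\in I$, and an isomorphism
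\[
\Psi\colon\QDM(\tX)\longrightarrow\varsigma_0^*\QDM(X)\oplus\bigoplus_{\alpha^{r-1}=-q}\varsigma_\alpha^*\QDM(Z)
\]
over $\C[q^{\pm1/\frs}][\![Q,\ttau,z]\!]$ that preserves the connections and the pairings. Moreover:
\begin{enumerate}
\item $\Psi$ and its inverse are correspondences, and the compatibilities are identities of correspondences. For $\sfH=\CH^*$, $\Psi$ is thus an isomorphism of Chow motives up to Tate twists.
\item If $\sfH$ is a Weil cohomology and $\{\phi_i\}$ is a basis, then $\ttau\mapsto(\varsigma_a)_{a\in I}$ is formally invertible.
\end{enumerate}
\end{theorem}

\begin{remark}
For $k=\C$ and singular cohomology this is \cite[Theorem 1.1]{Iri}; there the root of unity in $\alpha$ is moved into $\varsigma_\alpha$ by the divisor equation. Positive characteristic cannot be reached by lifting, since $Z$ need not lift even when $X$ is a projective space. There is also a foundational difficulty. Inseparable maps have infinitesimal automorphisms, so the stacks of stable maps are not Deligne--Mumford and the usual localization formula does not apply. We prove the required formula in Theorem \ref{thm:loc}.
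\end{remark}

\subsection{Logarithmic pairs}
Now let $X$ be smooth and quasi-projective. Let $\partial X$ be a simple normal crossings divisor, possibly empty, whose strata all meet $Z$ transversely. If $\partial X\neq\emptyset$ we assume $\operatorname{char}k=0$. Give $\tX$ and $Z$ the pulled-back logarithmic structures. Fix $g\ge0$, $n\ge1$ and contact orders, and let $\st$ denote stabilization of the induced map to $X$.

\begin{theorem}[see Theorem \ref{thm:main} and \S\ref{ss:log} for the details]\label{thm:B}
In the Chow group of $\Mb^{\log}_{g,n}(X)\times_{X^n}\tX^n$ we have
\[
\sum_\beta q^{-D\cdot\beta}(\st,\ev)_*[\Mb^{\log}_{g,n}(\tX,\beta)]^\vir=\sum_\Gamma\frac{\operatorname{Cont}_\Gamma}{|\Aut\Gamma|}.
\]
The sum runs over dual graphs with vertices labelled by $I$. The term $\operatorname{Cont}_\Gamma$ is the virtual class of the logarithmic maps to $X$ of type $\Gamma$ that send each vertex labelled $a$ into $F_a$, capped with a series in $\psi$- and $\kappa$-classes. This series is computed from $D$ and $c(N)$ by an explicit recursion.
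\end{theorem}

\begin{corollary}\label{cor:C}
Let $U\subset\Mb^{\log}_{g,n}(X)$ be an open substack over which $\chi(C',f^*N)\ge0$ for every connected subcurve $C'$ mapped into $Z$. Then on $U$ we have $\st_*[\Mb^{\log}_{g,n}(\tX,\beta)]^\vir=0$ for $D\cdot\beta<0$, and
\[
\sum_{D\cdot\beta=0}\st_*[\Mb^{\log}_{g,n}(\tX,\beta)]^\vir=[\Mb^{\log}_{g,n}(X)]^\vir-(1-r)^g\,\imath_*[\Mb^{\log}_{g,n}(Z)_{\chi(f^*N)=0}]^\vir .
\]
\end{corollary}

The hypothesis holds on the whole stack if $g\le1$ and $\det N$ is nef.

\begin{remark}[related works]
(1) Iritani's theorem underlies the theory of atoms \cite{KKPY}. In \cite{Iri2} he shows that, over $\C$, the decomposition respects Hodge structures and cohomology classes of algebraic cycles. Gu--Yu--Yu \cite{GYY} extended the theorem to simple GIT wall-crossings, and Cai \cite{Cai} to symplectic blowups. These results concern cohomology in genus zero and characteristic zero.

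(2) For $k=\C$, $g=0$, $\partial X=\emptyset$ and $\det N$ nonnegative on rational curves, Corollary \ref{cor:C} is due to Lee--Yun \cite{LY}. They lift numerical results of Chen--Du and Chen--Du--Fan type, extend earlier formulas of Gathmann and Lai, and also give a relative version under positivity.

(3) The use of a master space is taken from \cite{Iri}, where the copies of $Z$ are also related by monodromy. Rewriting localization as an $R$-matrix action is Givental's idea \cite{Giv}. Stabilization relative to a base appears in \cite{CGT}, localization with non-isolated orbits in \cite{FL}, and the graph sums follow \cite{PPZ,JPPZ}.
\end{remark}

\begin{remark}
We do not treat centres that are not transverse to $\partial X$. Theorem \ref{thm:main} has no restriction on the characteristic; we impose one for $\partial X\ne\emptyset$ because the references on logarithmic maps do. We draw no conclusion about rationality in positive characteristic, where weak factorization is unknown.
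\end{remark}

\subsection{Localization and monodromy}
Both theorems follow from one identity of bivariant classes over the stack of curves mapping to an auxiliary stack $\cB$. To prove it, we realize $X$, $Z$ and $\tX$ as fixed components of a master space $W$ that is \emph{Fano over $X$}. The Gromov--Witten classes of $W$ are then Laurent polynomials in $q$. Localization splits off the theories of $X$ and $Z$, each attached to one eigenvalue of the fibrewise quantum product of $W$. Every eigenvalue attached to $\tX$ is Galois conjugate over $\C(q)$ to one of these two kinds. Conjugating and taking leading terms gives the formula.

\subsection{Plan of the paper}
In \S\ref{s:pre} we set up the intersection theory. In \S\ref{s:geom} we diagonalize the fibrewise quantum connection of $\tX$ and state the main identity, which we prove in \S\ref{s:loc}. The results above are deduced in \S\ref{s:dec}. The localization theorem is proved in Appendix \ref{app}.

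\section{Preliminaries}\label{s:pre}

\subsection{Chow groups of stacks with finite stabilizers}\label{ss:chow}
Chow groups have complex coefficients. They do not change under purely inseparable extensions of $k$, so we assume $k$ perfect. Call a stack \emph{admissible} if it is a disjoint union of quotients $[P/GL_l]$, with $P$ a separated algebraic space of finite type and the action proper. Its Chow group is the product of the groups of \cite{EG}. For quasi-projective $Y$, the stack $\Mb_{g,n}(Y)$ of stable maps of all degrees is admissible \cite{AO}. Here $P$ parametrizes stable maps $f$ with a basis of sections of a high power of $\omega_C^{\log}\otimes f^*\cO(3)$.

An admissible $M$ of finite type has a finite surjection $v\colon V\to M$ from a scheme \cite[Theorem 2.7]{EHKV}. The group $\CH_*(M)$ is the coequalizer of $\CH_*(V\times_MV)\rightrightarrows\CH_*(V)$, by \cite{Kim} applied to the Borel construction. For any proper $f\colon M\to M'$ we can therefore define $f_*$ by $f_*v_*=(fv)_*$, the map $fv$ being representable. Two covers are dominated by a third, so $f_*$ is independent of $v$ and functorial. Since $v_*$ is onto, $f_*$ commutes with flat pullback, Gysin maps and Chern classes. The cover also shows that operational classes of positive codimension on $M$ are nilpotent.

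Let $M$ be admissible over an algebraic stack $\frM$ with separated diagonal of finite type. The bivariant group $\CH(M/\frM)$ consists of the compatible systems of maps $\CH_*(B)\to\CH_*(B\times_\frM M)$, for separated algebraic spaces $B\to\frM$ of finite type \cite[Ch.~17]{Ful}. Through the Borel construction, these maps extend to quotients of such spaces by linear algebraic groups. By alterations \cite{dJ}, a bivariant class is determined by its values on $[B]$ for smooth quasi-projective $B$. Over such a $B$ it acts by intersection with that value \cite[17.4.2]{Ful}, so any two bivariant classes commute. A quasi-smooth morphism of derived stacks has a bivariant fundamental class, compatible with composition and base change \cite{Man,Khan}.

\subsection{Stable maps}\label{ss:maps}
Until the end of \S\ref{s:loc} we work in the following setting. The stack $\cB$ is smooth of finite type with affine diagonal. The scheme $X$ is connected, quasi-projective and smooth over $\cB$. The closed subscheme $Z\subset X$ is connected, of codimension $r\ge2$, and also smooth over $\cB$. An \emph{$X$-space} is a scheme that is projective over $X$ and smooth over $\cB$.

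We always take $n\ge1$. Let $\frM_{g,n}$ be the derived stack of maps from prestable curves to $\cB$, and put $\sfM_{g,n}=\Mb_{g,n}(X)$. For an $X$-space $Y$, forgetting $m$ markings and stabilizing the map to $X$ gives
\[
\st\colon\Mb_{g,n+m}(Y)\to\sfM_{g,n}.
\]
Here we discard the components on which $2g-2+n\le0$ and the map to $X$ is constant. The morphism $\st$ is proper on each connected component.

The composite to $\frM_{g,n}$ is quasi-smooth. Indeed, the stack $\frD$ of contractions $C\to\overline C$ of prestable curves is \'etale over the stack of curves $C$ and flat over the stack of curves $\overline C$ (cf.\ \cite[Appendix B]{AMW}). Relative to the base change of $\frD$ to $\frM_{g,n}$, the tangent complex of $\Mb_{g,n+m}(Y)$ is $R\Gamma(C,f^*T_{Y/\cB})$. We write $[\Mb_{g,n+m}(Y)]^\vir$ for the fundamental class over $\frM_{g,n}$. Boundary divisors are derived fibre products over $Y$, and the map $\rho$ forgetting one marking is the universal curve. Hence these classes satisfy the usual splitting and forgetful axioms.

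For $s=\sum s_lz^l\in\CH^*(Y)[\![z]\!]$, we write $s(\psi_i)=\sum\psi_i^l\ev_i^*s_l$ and $\kappa(s)=\rho_*(s(\psi_{n+1})\cap\rho^*(-))$. Thus $\kappa(1)=0$, $\kappa(z)=2g-2+n$, and $\kappa(\xi)=\deg f^*\xi$ for a divisor $\xi$.

\subsection{Correspondences and graph sums}\label{ss:graph}
For $X$-spaces put $\Hom(Y,Y')=\CH_*(Y\times_XY')$. These correspondences form an additive category \cite{CH} with a transpose $c\mapsto c^t$, and they act by maps $\CH_*(M\times_XY)\to\CH_*(M\times_XY')$ for any $M\to X$. For $F=X$ or $Z$ the ring $\End(F)=\CH^*(F)$ is commutative and has trivial transpose. For a series $L(z)$ of correspondences put $L^\dagger(z)=L(-z)^t$. We call $L$ \emph{unitary} if $L^\dagger=L^{-1}$.

A \emph{theory} on $Y$ is a collection of symmetric classes
\[
\Theta_{g,n}\in\CH(\sfM_{g,n}\times_{X^n}Y^n/\frM_{g,n}).
\]
We call the factors $Y$ its \emph{slots}. The direct sum of theories on $Y$ and $Y'$ is the theory on $Y\sqcup Y'$ whose mixed components vanish.

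Let $L\in\Hom(Y,Y')[\![z]\!]$ be unitary, and let $\Theta$ be a theory on $Y'$. Put
\[
E_L(z,w)=\frac{1-L(z)L(w)^t}{z+w}\in\CH_*(Y'\times_XY')[\![z,w]\!].
\]
We define a theory $L^*\Theta$ on $Y$ as a sum over connected dual graphs $\Gamma$ of genus $g$ with $n$ legs, weighted by $1/|\Aut\Gamma|$. The term of $\Gamma$ is formed in four steps.
\begin{itemize}
\item Take the fundamental class of $\frM_\Gamma\to\frM_{g,n}$, the base change of the gluing map for prestable curves. Apply $\Theta_{g(v),n(v)}$ for each vertex $v$.
\item The two slots of an edge give a map to the smooth scheme $Y'\times_\cB Y'$. Intersect there with $E_L(\psi,\psi')$.
\item Apply $L(\psi_i)^t$ to the slot of the $i$th leg.
\item The maps to $X$ now agree at the nodes. Glue them and push forward.
\end{itemize}
On each component of $\sfM_{g,n}$ the sum is finite.

We have $(L_1L_2)^*=L_2^*L_1^*$. Indeed, $E_{L_1L_2}=E_{L_1}+L_1(z)E_{L_2}L_1(w)^t$, so both sides are the same sum over graphs with two kinds of edges (cf.\ \cite[\S2]{PPZ}). A block-diagonal $L$ respects direct sums, and $L^*$ commutes with the rescaling $\Theta_{g,n}\mapsto b^{2g-2+n}\Theta_{g,n}$.

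\subsection{Descendants}\label{ss:desc}
Let $\eta$ be a divisor class on $Y$ that is ample over $X$, and put $\partial=q\,d/dq$. For a \emph{background} $\bt\in q\CH^*(Y)[\![z,q]\!]$, define the theory
\begin{equation}\label{eq:Omega}
\Omega^{Y,\bt}_{g,n}=\sum_{m,\beta}\frac{q^{\eta\cdot\beta}}{m!}(\st,\ev)_*\Bigl(\prod_{j=1}^m\bt(\psi_{n+j})\cap[\Mb_{g,n+m}(Y,\beta)]^\vir\Bigr).
\end{equation}
We allow the virtual classes to be multiplied by factors that are compatible with splitting. The main example is the \emph{twist}
\begin{equation}\label{eq:twist}
e(R\Gamma(C,f^*V))^{-1}\prod_i\ev_i^*e(V)^{1/2},
\end{equation}
where $\Gm$ acts on the bundle $V$ with nonzero weights and the equivariant parameter is set to $1$. With this twist the unit is $\one=e(V)^{-1/2}$; without it $\one=1$.

Let $\dc{\cdots}$ denote the analogous sum over genus-zero maps that are constant in $X$, formed with ordinary virtual classes. A dot marks a slot that is kept. Put
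\[
S(z)=1+\dc{\frac{\cdot}{z-\psi},\cdot}=1+S_1z^{-1}+\cdots\in\End(Y)[z^{-1}][\![q]\!],\qquad A_Y=\eta+\partial S_1 .
\]
We write $[\ ]_+$, $[\ ]_-$ and $[\ ]_0$ for the nonnegative, negative and constant parts in $z$.

\begin{lemma}\label{lem:S}
\begin{enumerate}
\item We have $\dc{\frac{\cdot}{z-\psi},\frac{\cdot}{w-\psi}}=\frac{S(w)^tS(z)-1}{z+w}$. Hence $S$ is unitary, and every power series $f$ satisfies $f+\dc{f(\psi),\frac{\cdot}{-z-\psi}}=S^{-1}[Sf]_+$.
\item In \eqref{eq:Omega}, inserting $f(\psi_i)$ with $i\le n$ is the same as inserting $[Sf]_+(\st^*\psi_i)$.
\item Under a variation $\dot\bt$ of the background, $z\dot S=\dot S_1S$, with $\dot S_1=\dc{\cdot,\cdot,[S\dot\bt]_0}$. Moreover $z\partial S=A_YS-S\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) On genus-zero prestable curves, $\psi_1+\psi_2$ is the divisor of nodes separating the first two markings \cite{LP}. Write $z+w=(z-\psi_1)+(w-\psi_2)+(\psi_1+\psi_2)$ and use splitting. Setting $w=-z$ gives unitarity. The last formula follows by multiplying by $f$ and taking a residue.

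(2) The class $\psi_i-\st^*\psi_i$ is the divisor on which the $i$th marking lies on a rational tail contracted by $\st$ \cite{KM}. Use splitting and induction on the power of $\psi_i$.

(3) Apply (2) to three-point correlators, where $\st^*\psi_i=0$. This gives the first claim. By the divisor equation, $\partial S+z^{-1}S\eta$ is the variation of $S$ in the direction $\partial\bt+\eta(\one-[\bt/z]_+)$, which gives the second.
\end{proof}

\begin{lemma}\label{lem:kappa}
Let $F=X$ or $Z$, without twist, and let $\bt$ be topologically nilpotent. Let $\tau$ be the unique topologically nilpotent class such that $[e^{\tau/z}(z-\bt)]_+=zv(z)$ for a power series $v$. Then $S=e^{\tau/z}$, and on $\Mb_{g,n}(F)$
\begin{multline*}
\sum_m\frac1{m!}\rho^m_*\Bigl(\prod_{i\le n}f_i(\psi_i)\prod_j\bt(\psi_{n+j})\cap[\Mb_{g,n+m}(F)]^\vir\Bigr)\\
=\prod_i[e^{\tau/z}f_i]_+(\psi_i)\,e^{\kappa(\tau-z\log v)}\cap[\Mb_{g,n}(F)]^\vir .
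\end{multline*}
\end{lemma}
\begin{proof}
If $\bt=\sum t_lz^l$, the condition on $\tau$ is $\tau=\sum t_l\tau^l/l!$, which is solved by iteration. Let $\Phi$ be the left side. Varying $\bt$ in a direction $s$ adds one marking with the insertion $s(\psi)$. Push this marking forward, using
\[
f(\psi_i)=\rho^*f(\psi_i)+D_i\,\rho^*[f/z]_+(\psi_i),\qquad
\kappa(s)=(\rho^m)^*\kappa(s)+\sum_j[s/z]_+(\psi_{n+j}).
\]
Here $D_i$ is the $i$th section, on which the last $\psi$-class vanishes. We find that $\dot\Phi=\kappa(s)\Phi$ along the flow
\[
\dot\bt=[s\,(z-\bt)/z]_+,\qquad\dot f_i=-s(0)[f_i/z]_+ .
\]
Start at $\bt=0$. Flow for unit time with $s=-z\log v$, and then with $s=\tau$. This proves the formula. Comparing it with Lemma \ref{lem:S}(2) for constant maps with $(g,n)=(0,3)$ gives $[Sf]_0=[e^{\tau/z}f]_0$ for all $f$. Hence $S=e^{\tau/z}$.
\end{proof}

\section{Geometry of blowups}\label{s:geom}

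\subsection{The motive of the blowup}
Let $\jmath\colon D\to\tX$ and $\pi\colon D\to Z$ be the natural maps, and put $p=-[D]$. Give a class in $\CH_l(Y\times_XY')$ the \emph{weight} $\frac12(\dim Y+\dim Y')-l$. Weights add under composition.

Call $Y$ \emph{split} if it is isomorphic, via correspondences, to a union of $m_X$ copies of $X$ and $m_Z$ copies of $Z$. For such a union the endomorphisms of positive weight form a nilpotent ideal, with quotient $\mathrm{Mat}_{m_X}(\C)\times\mathrm{Mat}_{m_Z}(\C)$. The \emph{eigenvalues} of an endomorphism are those of its two matrices, and they have \emph{type} $X$ or $Z$ accordingly. Idempotents with the same reduction are conjugate, so a summand of a split space is split.

\begin{lemma}
The space $\tX$ is split, with $m_X=1$ and $m_Z=r-1$.
\end{lemma}
\begin{proof}
The correspondence $1-\varphi^*\varphi_*$ vanishes over $X\setminus Z$, so it comes from $D\times_ZD$. By the projective bundle formula it factors through $r$ copies of $Z$. Thus $\tX$ is split, and restriction to $X\setminus Z$ gives $m_X=1$. The number $m_Z$ is the rank of the composition pairing $\Hom(\tX,Z)\times\Hom(Z,\tX)\to\CH^0(Z)$. On $(p^i,p^j)$ this pairing is the codimension-zero part of $-\pi_*p^{i+j+1}$, so its rank is $r-1$.
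\end{proof}

\subsection{Frames}
Let $\cP=\bigcup_e\C(\!(q^{1/e})\!)$, and let $K\subset\cP$ be the algebraic closure of $\C(q)$. Let $\hK\subset\cP[\log q]$ be the ring generated by $K$ and the $\partial$-primitives of its elements. For a vector space $V$ we allow coefficients in $\bigcup_eV(\!(q^{1/e})\!)[\log q]$, which contains $V\otimes\hK$.

Let $Y$ be split, and let $A=A^t\in\End(Y)$ have coefficients in $\cP$ and distinct eigenvalues. Let $F_a$ be the type of the eigenvalue $a$. A \emph{frame} for $a$ is an $L\in\Hom(Y,F_a)[\![z]\!]$ such that
\begin{equation}\label{eq:frame}
LL^\dagger=1,\qquad z\partial L=\nu L-LA
\end{equation}
for some $\nu\in\CH^*(F_a)$ with $\nu^{(0)}=a$. A superscript $(i)$ denotes the part of codimension $i$.

\begin{lemma}\label{lem:frame}
Frames exist. The class $\nu$ is unique, and $L$ is unique up to a factor $\gamma\in\CH^*(F_a)[\![z]\!]$ with complex coefficients and $\gamma\gamma^\dagger=1$. One frame for each eigenvalue gives a unitary isomorphism $Y\to\bigsqcup_aF_a$. If $A$ is defined over $K$, then so are $\nu$ and $L(0)$, and $L$ is defined over $\hK$.
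\end{lemma}
\begin{proof}
The spectral idempotent $\Pi_a$ is a polynomial in $A$, so it is symmetric. Its reduction has rank one. Hence there are $u\colon Y\to F_a$ and $u'$ with $uu'=1$ and $u'u=\Pi_a$. The class $uu^t$ has the inverse $u'^tu'$. The maps $(uu^t)^{-1/2}u$ form an isomorphism $L^\circ\colon Y\to\bigsqcup F_a$ with inverse $L^{\circ t}$, and $\nu=L^\circ AL^{\circ t}$ is diagonal.

Put $\Xi=(\partial L^\circ)L^{\circ t}$. It is antisymmetric, so its diagonal blocks vanish. Starting from $R_0=1$, define off-diagonal $R_j$ and diagonal $\gamma_j$ for $j\ge1$ by
\begin{equation}\label{eq:rec}
[\nu,R_{j+1}]+\gamma_{j+1}=\partial R_j+R_j\Xi-\sum_{i=1}^j\gamma_iR_{j+1-i}.
\end{equation}
This is possible because $[\nu,-]$ is invertible on off-diagonal blocks. We have $\gamma_1=0$, and
\[
L=\exp\Bigl(-\sum_{j\ge2}z^{j-1}\partial^{-1}\gamma_j\Bigr)\Bigl(\sum_jR_jz^j\Bigr)L^\circ
\]
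solves the differential equation in \eqref{eq:frame}.

For two solutions $(L,\nu)$ and $(L',\nu')$, the product $\gamma=L'L^\dagger$ satisfies $z\partial\gamma=\nu'\gamma-\gamma\nu$. If the eigenvalues differ, the lowest coefficient in $z$ shows that $\gamma=0$. So for the solution just constructed, $LL^\dagger$ is diagonal, constant and equal to $1$ at $z=0$. Then $(LL^\dagger)^{-1/2}L$ is unitary. Any other frame is $\gamma$ times one of its components, with $\gamma\gamma^\dagger=1$. Thus $\gamma(0)=\pm1$, and the equation for $\gamma$ forces $\nu'=\nu$ and $\partial\gamma=0$.
\end{proof}

We say that a frame $L_a$ \emph{splits off} a theory $\Theta$ from a theory $\Omega$ on $Y$ if
\[
\Omega=(L_a,L')^*(\Theta\oplus\Theta')
\]
for some unitary $(L_a,L')\colon Y\to F_a\sqcup Y'$ and some $\Theta'$. This then holds for every such $L'$, because two choices differ by a unitary map of the complements.

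\subsection{The blowup formula}\label{ss:formula}
Let $\Omega^\tX$ and $A$ be the theory and the operator of \S\ref{ss:desc} for $Y=\tX$, $\eta=p$ and $\bt=0$. The two-point class of $j$ times an exceptional line has dimension $\dim X-1+j(r-1)$. It lives on $D\times_ZD$, which has dimension $\dim X+r-2$. So only $j=1$ contributes. Lines are unobstructed, and therefore
\begin{equation}\label{eq:A}
A=p+q\,\jmath_*\pi^*\pi_*\jmath^* .
\end{equation}
For invertible $\nu\in\CH^*(Z)$ put $e_\nu(N)=\sum c_i(N)\nu^{r-i}$ and $u_\nu=\pi_*(\nu-p)^{-1}\jmath^*$. From $\pi_*(\nu-p)^{-1}=1/e_\nu(N)$ and $\jmath^*\jmath_*=-p$ we get
\begin{equation}\label{eq:u}
u_\nu A=\nu u_\nu-\Bigl(1+\frac{q\nu}{e_\nu(N)}\Bigr)\pi_*\jmath^*,\qquad
u_\nu u_\nu^t=\frac{d}{d\nu}\frac{\nu}{e_\nu(N)} .
\end{equation}
For $\alpha^{r-1}=-q$, let $\nu_\alpha=\alpha-c_1(N)/(r-1)+\cdots$ be the solution of $e_\nu(N)+q\nu=0$. By \eqref{eq:u}, $\alpha$ is an eigenvalue of type $Z$, and $\nu_\alpha$ is its class in \eqref{eq:frame}. Restriction to $X\setminus Z$ shows that the eigenvalue of type $X$ is $0$, and that its class $\nu_0$ is supported on $Z$. So $I$ is the set of eigenvalues of $A$.

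Give $z$, $q$ and $\log q$ the weights $1$, $r-1$ and $0$. Then $A$ has weight $1$. Run the proof of Lemma \ref{lem:frame} with $u=u_{\nu_\alpha}$ and $u=\varphi_*\Pi_0$. For $j\ge2$ the class $\gamma_j$ has negative weight $1-j$, so it has a homogeneous primitive without logarithms. We obtain frames $L_a$ of weight $0$ over $\C[q^{\pm1/\frs}]$, unique up to sign. Put $L=(L_a)_{a\in I}$.

Write $L_a1=c_av_a(z)$, where $c_a$ is a scalar and $v_a^{(0)}(0)=1$. We choose the sign of $L_0$ so that $c_0=1$. By \eqref{eq:u}, $c_\alpha^2=\alpha^{-r}/(1-r)$. Define
\[
\tau_a=\sum_{i\ge2}\frac{r-1}{1-i}\,\nu_a^{(i)},\qquad\text{so that}\quad\partial\tau_a=\nu_a^{(\ge2)}.
\]
Both $\tau_a$ and $v_a-1$ involve only negative powers of $q$. Finally, let $\Theta^a$ be the theory on $F_a$ obtained by pushing forward
\[
c_a^{2-2g-n}\;a^{-\deg f^*N}\;e^{\kappa(\tau_a-z\log v_a)}\cap[\Mb_{g,n}(F_a)]^\vir,
\]
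where the second factor is omitted for $a=0$.

\begin{theorem}\label{thm:main}
Over any field and for any $\cB$ as in \S\ref{ss:maps}, we have $\Omega^\tX=L^*\bigl(\bigoplus_{a\in I}\Theta^a\bigr)$.
\end{theorem}

The right side does not change when $L_a$ and $c_a$ change sign.

\subsection{Perturbations}
We extend weights to theories. A class of relative dimension $l$ on $\sfM_{g,n}\times_{X^n}\prod Y_i$ has weight
\[
l_0-l+\tfrac12\sum_i(\dim Y_i-\dim X),
\]
where $l_0$ is the virtual dimension of $\sfM_{g,n}$ over $\frM_{g,n}$. Weights add in graph sums, with an extra $1$ for each edge. The theories $\Omega^\tX$ and $\Theta^a$ have weight $0$, and $E_L$ has weight $-1$. We write $O_{>w}$ for a sum of terms of weight greater than $w$.

\begin{lemma}\label{lem:pert}
Let $A'\in\End(\tX)[\![q]\!]$ be symmetric, with $A'=A+O_{>1}$. Its eigenvalues are $a'=a+O_{>1}$ for $a\in I$, with the same types. Every frame for $a'$ has the form $\pm L_a+O_{>0}$, and its class $\nu'$ is $\nu_a+O_{>1}$.
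\end{lemma}
\begin{proof}
The first claim follows by conjugating with $L(0)$. The differences of the eigenvalues then have leading terms of weight $1$. The spectral idempotents are homogeneous polynomials in $A'$, the eigenvalues and the inverses of these differences. Hence $\Pi_a'=\Pi_a+O_{>0}$.

Run the proof of Lemma \ref{lem:frame} with $u=L_a(0)\Pi'_a$. The operations used are square roots of elements $1+O_{>0}$, the inverse of $[\nu',-]$, the derivation $\partial$, and termwise primitives. Each is compatible with taking the part of lowest weight, so we obtain a frame $L_a+O_{>0}$. Any constant $\gamma$ with $\gamma\gamma^\dagger=1$ is $\pm1+O_{>0}$.
\end{proof}

\section{Localization and monodromy}\label{s:loc}

\subsection{Localization with non-reduced stabilizers}
Let $T=\Gm$, with equivariant parameter $\lambda$. For a stack $M$ with a $T$-action, $M^T$ denotes the stack of sections of $[M/T]\to BT$.

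\begin{theorem}[Appendix \ref{app}]\label{thm:loc}
Let $M=[P/GL_l]$ be a quasi-smooth derived stack that is admissible of finite type. Let $T$ act on $P$, commuting with $GL_l$. After $T$ is replaced by a sufficiently divisible cover, the map $\epsilon\colon M^T\to M$ is finite, and
\[
[M]^\vir=\epsilon_*\frac{[M^T]^\vir}{e(N^\vir)}\quad\text{in }\CH_*^T(M)/(\lambda-1).
\]
Here $N^\vir$ is the moving part of the tangent complex, including its term in degree $-1$.
\end{theorem}

Passing to a cover only rescales $\lambda$. We suppress it and allow fractional weights.

\subsection{Localization as a graph sum}
Let $W$ be an $X$-space with a $T$-action over $X$, and let $\eta$ be an equivariant divisor class that is ample over $X$. Put $F=W^T$ and $\lambda=1$. We restrict every slot $W$ to $F$ and multiply it by $e(N_{F/W})^{-1/2}$. This turns the diagonal of $W$ into the diagonal of $F$, and the unit into $\one=e(N_{F/W})^{-1/2}$.

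The equivariant invariants of $W$ without background thus give a theory $\Omega^W$ on $F$, correlators $\cor{\cdots}$, and operators $S_W$, $A_W$ in $\End(F)$. They satisfy parts (1) and (3) of Lemma \ref{lem:S}. For $F$ itself we use the twist \eqref{eq:twist} by $N_{F/W}$, and the notation $\Omega^{F,\bt}$, $\dc{\cdots}$, $S$, $A_F$. These are direct sums over the components of $F$. In all of these we may insert a further weight $x^{h\cdot\beta}$, with $h$ nef and $x\in\{0,1\}$.

\begin{proposition}\label{prop:loc}
There are a background $\bt$ and a unitary $L_W\in\End(F)[\![z,q]\!]$, equal to $1$ at $q=0$, such that
\[
\Omega^W=L_W^*\,\Omega^{F,\bt},\qquad z\partial L_W=A_FL_W-L_WA_W,\qquad[S(z\one-\bt)]_+=zL_W\one .
\]
The coefficient of $q^j$ in $\bt$ is supported on the curves of $\eta$-degree $j$ contracted in $X$.
\end{proposition}
\begin{proof}
It suffices to prove the first identity after evaluation on a smooth $B\to\frM_{g,n}$. Apply Theorem \ref{thm:loc} to $B\times_{\frM_{g,n}}\Mb_{g,n}(W)$. The torus acts trivially on $\sfM_{g,n}$, whose stabilizers are finite. So the fixed stack and its normal complex are pulled back from $\Mb_{g,n}(W)^T$.

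That stack parametrizes stable maps with a $T$-action on the marked curve that makes the map equivariant. An irreducible component is of one of two kinds. Either it is pointwise fixed and maps to $F$, or it is \emph{moving}. A moving component is a $\PP^1$ with at most two special points, and it is contracted in $X$. Inseparable covers of orbits are of this kind.

Call a maximal connected union of fixed components a \emph{vertex}. Call it \emph{essential} if $\st$ does not contract it to a point. Removing the essential vertices leaves trees, each of which lies in a fibre of $C\to\overline C$. Such a tree has at most two points among its markings and attaching nodes. So it is a \emph{tail} (one node), a \emph{leg} (a node and a marking) or a \emph{bridge} (two nodes).

At an attaching node one branch is moving and the other is fixed. The smoothing parameter has nonzero weight, so the node persists in equivariant deformations. Up to automorphisms of the graph, the fixed stack is therefore a derived fibre product over $F$. Its factors are the stacks of stable maps to $F$ at the essential vertices, and the fixed stacks of the trees. By the normalization sequence, $1/e(N^\vir)$ is the product of the corresponding classes of the factors and of $e(N_{F/W})/(-\psi-\psi')$ at each attaching node. Our normalization of slots absorbs the numerators.

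The tails, legs and bridges thus contribute
\[
\bt=\cor{\frac{\cdot}{-z-\psi}}^{\mv},\quad
\ell=1+\cor{\cdot,\frac{\cdot}{-z-\psi}}^{\mv},\quad
\mathsf b=\cor{\frac{\cdot}{-z-\psi},\frac{\cdot}{-w-\psi}}^{\mv}.
\]
The superscript selects the fixed loci on which each marking with a denominator lies on a moving component. There $\psi$ is invertible, and we expand at $z=w=0$. By Lemma \ref{lem:S}(2), $\Omega^W$ is a graph sum with vertices $\Omega^{F,\bt}$, with legs $L_W:=[S\ell]_+$, and with edges $E:=[S(z)\,\mathsf b\,S(w)^t]_+$. The last truncation is in both variables.

Put $M(z)=S_W(z)^{-1}=1+\cor{\cdot,\frac{\cdot}{-z-\psi}}$. Its coefficients in $q$ are rational in $z$, and we expand them at $z=0$. Decompose its fixed loci in the same way around the second marking. With Lemma \ref{lem:S}(1) this gives
\[
M=\ell+\dc{\ell(\psi),\frac{\cdot}{-z-\psi}}=S^{-1}L_W .
\]
So $L_W=SM$ is unitary, and Lemma \ref{lem:S}(3) gives its differential equation.

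Next decompose $\cor{\frac{\cdot}{-z-\psi},\frac{\cdot}{-w-\psi}}$ around both markings. Either they lie on one vertex, or they are joined through a bridge. By Lemma \ref{lem:S}(1),
\[
\frac{1-M(z)M(w)^t}{z+w}=\frac{1-S(z)^{-1}(S(w)^{-1})^t}{z+w}+S(z)^{-1}E\,(S(w)^{-1})^t .
\]
Hence $E=E_{L_W}$, which proves the first identity.

Finally, the string equation gives $zM\one=z\one-\cor{\frac{\cdot}{-z-\psi}}$. The loci with the marking on a vertex contribute only negative powers of $z$. So $[zM\one]_+=z\one-\bt$, and the third identity follows.
\end{proof}

\subsection{The master space}
Let $T$ act on the coordinates of $\PP^r$ with weights $-w_i$, where $w_0=0$ and $w_i=2i-1$ for $1\le i\le r$. Let $o_0,\dots,o_r$ be the fixed points. Let $H$ be the hyperplane through $o_1,\dots,o_r$, with equivariant class $h$, so that $h|_{o_i}=w_i$. Put
\[
W=\operatorname{Bl}_{Z\times H}(X\times\PP^r),\qquad\eta=3h-\hD,
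\]
where $\hD$ is the exceptional divisor. We insert the weight $x^{h\cdot\beta}$, and we shall use both $x=0$ and $x=1$.

The fixed components are $X$ over $o_0$, and copies $\tX_i$ of $\tX$ and $Z_i$ of $Z$ over each $o_i$ with $i\ge1$. Their data are as follows; we omit the normal summands that are trivial bundles with nonzero weights.
\[
\begin{array}{c|ccc}
&X&\tX_i&Z_i\\\hline
\eta&0&3w_i+p&2w_i\\
\text{normal bundle}&0&\cO(-D)\text{ with weight }w_i&N\text{ with weight }-w_i
\end{array}
\]

Locally on $X$, the ideal of $Z\times H$ twisted by $\cO(1)$ is generated by sections. So $h$ and $h-\hD$ are nef over $X$, and their positive combinations are ample over $X$. In particular this holds for $\eta=2h+(h-\hD)$ and for $c_1(W)-c_1(X)=h+r(h-\hD)$.

\begin{lemma}\label{lem:poly}
The operator $A_W$, and the class $\Omega^W$ on each component of $\sfM_{g,n}$, are Laurent polynomials in $q$.
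\end{lemma}
\begin{proof}
The term of degree $\beta$ comes from an equivariant cycle on $W\times_XW$, or on $\sfM_{g,n}\times_{X^n}W^n$. Its dimension, or relative dimension, is a constant plus $(c_1(W)-c_1(X))\cdot\beta$. So it vanishes when this degree is large. By relative ampleness the remaining maps form a bounded family.
\end{proof}

For a fixed component $F'$, let $L_{F'}\colon F\to F'$ be the corresponding component of $L_W$. Put $Y=\tX_1$, and let $b$ be the codimension-zero part of $e(N_{Y/W})^{1/2}$.

\begin{lemma}\label{lem:lead}
We have
\[
\Omega^{Y,\bt}_{g,n}=b^{2g-2+n}\Omega^\tX_{g,n}+O_{>0},\qquad A_Y=3+A+O_{>1},\qquad L_Y\one=b^{-1}+O_{>0}.
\]
The eigenvalues of $A_W$ are distinct, and each belongs to $A_{F'}$ for exactly one component $F'$.
\end{lemma}
\begin{proof}
A curve contracted in $X$ with $\eta\cdot\beta=1$ has $h\cdot\beta=0$ and $\hD\cdot\beta=-1$, so it lies over $Z$. Hence the coefficient of $q$ in $\bt|_Y$ has no part of codimension zero. All terms of $\bt|_Y$ therefore have weight at least $2$, and each background insertion raises the weight.

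The codimension-zero part of the twist is $b^{2g-2+n}w_1^{-p\cdot\beta}=b^{2g-2+n}$. This gives the first two formulas. The third holds because $L_W$ is a power series that equals $1$ at $q=0$.

The same argument applies to $\tX_i$, with $3w_i$ and $q/w_i$ in place of $3$ and $q$. So each $A_{\tX_i}$ has distinct eigenvalues by Lemma \ref{lem:pert}. Eigenvalues from different components have different constant terms $0$, $3w_i$, $2w_i$. Finally, $L_W(0)$ conjugates $A_W$ to $A_F$.
\end{proof}

\begin{lemma}\label{lem:conj}
\begin{enumerate}
\item Let $x=1$. The eigenvalue of $A_X$ is conjugate over $\C(q)$ to the eigenvalue of type $X$ of $A_Y$. Moreover $A_X^{(1)}=0$.
\item Let $x=0$. Let $\theta=-1+O(q)$ solve $(1+\theta)\theta^{r-1}=-q$. Then $A_{Z_1}^{(0)}=3+\theta$ and $A_{Z_1}^{(1)}=-c_1(N)\,\partial\theta/\theta$. The eigenvalue $3+\theta$ is conjugate over $\C(q)$ to every eigenvalue of type $Z$ of $A_Y$.
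\end{enumerate}
\end{lemma}
\begin{proof}
(1) Over $X\setminus Z$ the space $W$ is a product. There $A_W$ is the scalar matrix of $3h\star$ for $\PP^r$, to which only lines contribute by dimension. So the eigenvalues of type $X$ are $3y$, where $\prod_{i=0}^r(y-w_i)=q^3$. This polynomial is irreducible, by Eisenstein's criterion in the variable $q$. Also $A_X$ is scalar on $X\setminus Z$, and $\CH^1(X)=\CH^1(X\setminus Z)$ since $r\ge2$.

(2) Only curves contracted in $X\times\PP^r$ contribute to $A_W$. So $A_W-3h$ is the equivariant form of \eqref{eq:A} for the blowup $W$. Over $o_1$ the normal bundle of the centre is $N$ plus a line of weight $1$. By \eqref{eq:u}, each solution $\nu$ of
\[
(\nu+1)\,e_\nu(N)+q\nu=0,\qquad\nu^{(0)}\ne0,
\]
gives a map $u\colon F\to Z$ with $uA_W=(3+\nu)u$. The $Z_1$-component of $u$ is invertible. Hence $3+\nu$ is the class in \eqref{eq:frame} for an eigenvalue of type $Z$.

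The possible $\nu^{(0)}$ are the $r$ roots of $(1+y)y^{r-1}+q$, which is irreducible. By their constant terms, the root $\theta$ belongs to $Z_1$ and the other $r-1$ roots belong to $Y$. Put $P(y)=(1+y)y^{r-1}$. In codimension one the equation reads $P'(\theta)\nu^{(1)}+P(\theta)c_1(N)/\theta=0$. Since $P'(\theta)\partial\theta=P(\theta)$, this gives $A_{Z_1}^{(1)}$.
\end{proof}

\begin{lemma}\label{lem:block}
Let $(x,F')=(1,X)$ or $(0,Z_1)$. Then $L_{F'}$ is a frame for $A_W$, with $\nu=A_{F'}$. Write $L_{F'}\one=cv$, with $c$ scalar and $v^{(0)}(0)=1$. The frame $L_{F'}$ splits off from $\Omega^W$ the theory
\begin{equation}\label{eq:block}
\Theta=c^{2-2g-n}\;\theta^{-\deg f^*N}\;U\,e^{\kappa(\tau'-z\log v)}\cap[\Mb_{g,n}(F')]^\vir,
\end{equation}
where the second factor is omitted for $X$. Here $\tau'$ has codimension at least $2$, $\partial\tau'=\nu^{(\ge2)}$, and $U$ is an operational class with complex coefficients and $U^{(0)}=1$.
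\end{lemma}
\begin{proof}
By Proposition \ref{prop:loc}, $L_{F'}$ is a frame and splits off $\Omega^{F',\bt}$. The first factor of \eqref{eq:twist} is compatible with forgetting markings. The second factor replaces the background by $\bt/\one$. By Lemma \ref{lem:kappa} we have $S=e^{\tau/z}$ on $F'$. With the third identity of Proposition \ref{prop:loc}, that lemma shows that $\Omega^{F',\bt}$ is the twist times
\[
e^{\kappa(\tau-z\log(L_{F'}\one/\one))}\cap[\Mb_{g,n}(F')]^\vir .
\]
By Lemma \ref{lem:S}(3), $\partial\tau=\nu-\eta|_{F'}$, and $\tau$ vanishes at $q=0$. By Lemma \ref{lem:conj}, $\tau^{(1)}$ is $0$ for $X$ and $-c_1(N)\log(-\theta)$ for $Z_1$.

The codimension-zero part of the twist is $(\one^{(0)})^{2-2g-n}$, times $(-1)^{\deg f^*N}$ for $Z_1$. Collecting the scalars gives \eqref{eq:block}, with $\tau'=\tau^{(\ge2)}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
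Every $\sigma\in\operatorname{Gal}(K/\C(q))$ commutes with $\partial$. We first extend it to $\hK$. Ostrowski's theorem \cite{Kol} states that primitives of elements of $K$ are algebraically independent over $K$ unless a nontrivial $\C$-linear combination of them lies in $K$. So $\hK$ is the polynomial ring over $K$ on primitives of a basis of $K/\partial K$. Sending the primitive of a basis element $y$ to a primitive of $\sigma y$ extends $\sigma$ to a homomorphism $\hK\to\hK$ that commutes with $\partial$.

Fix $a\in I$. Take $(x,F')=(1,X)$ if $a=0$, and $(x,F')=(0,Z_1)$ otherwise. By Lemmas \ref{lem:pert}, \ref{lem:lead} and \ref{lem:conj}, some $\sigma$ takes the eigenvalue of $A_{F'}$ to the eigenvalue $3+a+O_{>1}$ of $A_Y$. For $a\ne0$ this means $\sigma\theta=a+O_{>1}$.

By Lemmas \ref{lem:frame} and \ref{lem:poly}, all frames for $A_W$ are defined over $\hK$. Hence so are $v$ and $\tau'$ in \eqref{eq:block}, while $c,\theta\in K^\times$. Complete $L_{F'}$ to a unitary map by frames. The statement that $L_{F'}$ splits off $\Theta$ is then a collection of identities over $\hK$. Now $\sigma$ fixes $\Omega^W$, $A_W$ and $\one$. So $\sigma L_{F'}$ is a frame, and it splits off $\sigma\Theta$ from $\Omega^W$.

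If $L'_a$ is a frame of $A_Y$ for the eigenvalue $3+a+O_{>1}$, then $L_a'L_Y$ is a frame of $A_W$ for the same eigenvalue. By the uniqueness in Lemma \ref{lem:frame}, we can choose $L'_a$ so that $\sigma L_{F'}=L_a'L_Y$. Complete it to a system $L'$ of frames for $A_Y$. By Proposition \ref{prop:loc}, the theory $(L'^{-1})^*\Omega^{Y,\bt}$ has the following two properties: its component with all slots $a$ is $\sigma\Theta$, and its components mixing $a$ with other labels vanish.

We now take the parts of weight $0$. After changing signs in $L$, Lemma \ref{lem:pert} gives $L'=L+O_{>0}$. By Lemma \ref{lem:lead},
\[
(L'^{-1})^*\Omega^{Y,\bt}=b^{2g-2+n}(L^{-1})^*\Omega^\tX+O_{>0},\qquad
\sigma(cv)=L_a'L_Y\one=b^{-1}L_a1+O_{>0}.
\]
Thus $\sigma c=b^{-1}c_a(1+O_{>0})$ and $\sigma v=v_a+O_{>0}$. The class $\sigma\tau'$ is a primitive of $\nu_a^{(\ge2)}+O_{>1}$. Its constants of integration have weight at least $2$, so $\sigma\tau'=\tau_a+O_{>1}$. Finally $U=1+O_{>0}$, and $\kappa$ lowers weights by one. Hence
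\[
\sigma\Theta=b^{2g-2+n}\Theta^a+O_{>0}.
\]
So the $a$-component of $(L^{-1})^*\Omega^\tX$ is $\Theta^a$, and the mixed components involving $a$ vanish. This holds for every $a\in I$, which proves the theorem. \qed

\section{Decomposition of virtual classes and quantum $D$-modules}\label{s:dec}

\subsection{Logarithmic maps}\label{ss:log}
We prove Theorem \ref{thm:B}. Let $\partial X$ have $s$ components. Put $\cB_0=[\mathbb A^s/\Gm^s]$ and $\cB=\cB_0\times B\Gm$. The components of $\partial X$ and an ample line bundle define a smooth map $X\to\cB$. By transversality, $Z\to\cB$ is smooth as well.

Let $\frL$ parametrize minimal logarithmic maps from prestable curves to $\cB_0$ with the given contact orders, together with a line bundle $\mathcal L$ such that $\omega_C^{\log}\otimes\mathcal L^3$ is ample. For $s=0$ this is an open substack of the universal Picard stack, over any field. In general $\frL$ is pure-dimensional \cite{AW}, and it is representable and separated over the underlying prestable maps \cite{GS,ACGS}. Bounded families of polarized curves with line bundles and sections are quotients of quasi-projective schemes. So the open substacks of $\frL$ of finite type are quotients of separated algebraic spaces, and we can evaluate bivariant classes on $[\frL]$.

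For $Y=X$ or $Z$, the stack $\frL\times_{\frM_{g,n}}\Mb_{g,n}(Y)$ is $\Mb^{\log}_{g,n}(Y)$. The value of the bivariant class is the usual virtual class \cite{AW}. The factor $B\Gm$ contributes a smooth morphism, which has no effect by functoriality.

For $Y=\tX$ we must compare $C$ with $\overline C$. Suppose that a logarithmic map $C\to\cB_0$ has an underlying map that factors through $\overline C$. It is given by piecewise linear functions that are balanced at the contracted vertices. These functions are constant on contracted trees and linear along contracted chains. So the logarithmic map factors uniquely through $\overline C$ (cf.\ \cite[Appendix B]{AMW}).

Locally, the map from $\frD$ to the stack of curves $\overline C$ is given by products $t=t_1\cdots t_j$ of smoothing parameters. It is flat, integral and saturated, so its ordinary and logarithmic base changes agree. The base change of $\frD$ to $\frL$ is therefore \'etale over the stack of logarithmic maps from $C$ with a line bundle. Its fundamental class is the pullback of $[\frL]$. We again obtain the usual class $[\Mb^{\log}_{g,n}(\tX)]^\vir$.

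Theorem \ref{thm:B} is the value of Theorem \ref{thm:main} on $[\frL]$. The term $\operatorname{Cont}_\Gamma$ is the value of the term of $\Gamma$ in \S\ref{ss:graph}, with vertices $\Theta^a$, legs $L_a$ and edges $E_L$. The recursion is \eqref{eq:rec}. \qed

\subsection{Proof of Corollary \ref{cor:C}}
Insert $1$ in every slot. We bound the exponent of $q^{1/(r-1)}$ in the term of a graph. Write $\chi_v=\chi(C_v,f^*N)$ for a vertex $v$ mapped to $Z$.
\begin{itemize}
\item A vertex or leg of type $X$ contributes at most $0$.
\item A vertex of type $Z$ contributes at most $-\chi_v+r\,n(v)/2$, and a leg on it at most $-r/2$.
\item Since $E_L$ has weight $-1$, an edge contributes at most $-1$. It contributes at most $-1-r/2$ if its ends have different types.
\end{itemize}
Let $C'$ run over the connected subcurves formed by the vertices of type $Z$. The total is at most
\[
-\sum_{C'}\chi(C',f^*N)-\#\{\text{edges}\}.
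\]
On $U$, therefore, positive powers of $q$ do not occur, and only graphs without edges contribute to $q^0$. The vertex $0$ gives $[\Mb_{g,n}^{\log}(X)]^\vir$. The vertices $\alpha$ contribute only where $\chi=0$, with the total coefficient
\[
\sum_\alpha c_\alpha^{2-2g}\alpha^{-\deg f^*N}=(r-1)(1-r)^{g-1}=-(1-r)^g .\qed
\]

\subsection{Proof of Theorem \ref{thm:A}}
Let $X$ be projective and $\partial X=\emptyset$. Evaluation on $[\frL]$ turns the results above into identities of ordinary cycles. We weight them by $Q^d$, push them to products of the targets, and pass to $\sfH$. All operators below are correspondences. Lemma \ref{lem:S} also holds with $X$ replaced by $\operatorname{Spec}k$, with Novikov variables in place of $q$, and with insertions from $\sfH$; its proof uses only identities of cycles. We write $S_Y(\bt)$ for the resulting operator.

Let $\delta$ be one of the derivations $\partial_{\ttau^i}$, $\xi Q\partial_Q$, $\partial$, where $\xi$ comes from $X$. Let $C_\delta$ be $\phi_i\star_\ttau$, $\xi\star_\ttau$, $p\,\star_\ttau$ respectively, and let $C^0_\delta$ be $0$, $\xi$, $A$.

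\subsubsection{Removing the exceptional curves}
Define $\overline S$ by the formula for $S$, using the genus-zero classes $\Omega^\tX$, the $\psi$-classes of $\sfM_{0,n}$ and the background $\ttau$. Let $S^0$ be the operator of \S\ref{ss:desc} for $\tX\to X$ and $\bt=0$. Lemma \ref{lem:S}(2) gives $S_\tX(\ttau)=\overline SS^0$. So $\overline S$ is unitary, and
\begin{equation}\label{eq:Sbar}
z\delta\overline S=C_\delta\overline S-\overline SC_\delta^0 .
\end{equation}

\subsubsection{The sum over trees}
Expand $\overline S^{-1}=\overline S^\dagger$ by Theorem \ref{thm:main}, and consider the vertex that carries the output marking. Let $\bt$ be $L(z)\ttau$ plus the sum of all subtrees, attached by an edge, that carry only background markings. Let $\ell$ be $L(z)$ plus the sum of the subtrees that carry the input marking. Let $\dc{\cdots}_\Theta$ and $S_\Theta$ refer to the theory $\bigoplus\Theta^a$ with the background $\bt$. Put $G=\dc{\ell(\psi),\frac{\cdot}{-z-\psi}}_\Theta$.

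Attaching the output leg $L(\psi)^t$, or the edge $E_L(z,\psi)$, to this vertex gives respectively
\[
\overline S^{-1}=1+[L^{-1}G]_-,\qquad\ell=L-L[L^{-1}G]_+ .
\]
Hence $L\overline S^{-1}=\ell+G$. The $\kappa$-classes are additive under splitting, so Lemma \ref{lem:S}(1) applies to the $\Theta^a$. It gives $\ell+G=S_\Theta^{-1}[S_\Theta\ell]_+$. Therefore the unitary operator
\[
\Psi^-=S_\Theta\,L\,\overline S^{-1}
\]
has no negative powers of $z$. It equals $L$ at $Q=\ttau=0$.

\subsubsection{The change of variables}
We work over $\C(\!(q^{-1/\frs})\!)[\![Q,\ttau]\!]$, where $\tau_a$, $v_a-1$ and $\bt$ are topologically nilpotent. Let $\bt_a$ be the $a$-component of $\bt$. By Lemma \ref{lem:kappa}, the $a$-block of $S_\Theta$ is $S_{F_a}(\bt')e^{-\tau_a/z}$, where
\[
\bt'=z-[e^{-\tau_a/z}(zv_a-\bt_a/c_a)]_+ .
\]
Put $\bt''=\bt'-\bt'(0)$. Consider the path of backgrounds $y(\varepsilon)+\varepsilon\bt''$ defined by $y(1)=\bt'(0)$ and $\dot y=-[S_{F_a}\bt'']_0$. This equation can be solved by iteration, because $\bt''$ is topologically nilpotent. By Lemma \ref{lem:S}(3), $S_{F_a}$ is constant along the path. So $S_{F_a}(\bt')=S_{F_a}(y_a)$, where $y_a=y(0)$ does not depend on $z$.

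Put $\varsigma_a=y_a+(r-1)a$ and $\Psi(z)=\Psi^-(-z)$. All constructions are homogeneous. So the coefficients of $\Psi$ and $\varsigma_a$ are Laurent polynomials in $q^{1/\frs}$. As $\varsigma_a$ is even and has weight $1$, it involves only powers of $q^{1/(r-1)}$.

\subsubsection{Compatibility with the connection}
Put $\xi_\delta=0$ for $\delta=\partial_{\ttau^i}$ and $\xi_\delta=\xi|_{F_a}$ for $\delta=\xi Q\partial_Q$. For $\delta=\partial$ put $\xi_\delta=\nu_a^{(1)}$, which is $0$ for $a=0$ and $-c_1(N)/(r-1)$ otherwise. Then $\delta$ acts on the Novikov variable of $F_a$ through $\xi_\delta$, so
\[
z\delta S_{F_a}(y_a)=(\xi_\delta+\delta y_a)\star_{y_a}S_{F_a}(y_a)-S_{F_a}(y_a)\xi_\delta .
\]
Combine this with \eqref{eq:frame}, with \eqref{eq:Sbar} and with $\nu_a=a+\nu_a^{(1)}+\partial\tau_a$. We obtain
\[
z\delta\Psi^-=C'_\delta\Psi^--\Psi^-C_\delta,\qquad C'_\delta=\bigoplus_a(\xi_\delta+\delta\varsigma_a)\star_{\varsigma_a}.
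\]
Thus $\Psi$ intertwines $z\delta+C_\delta$ with $z\delta+C_\delta'$.

Let $\mathcal E$ be the Euler derivation in $(q,Q,\ttau)$. We have $c_1(\tX)=c_1(X)+(r-1)p$ and $c_1(Z)=c_1(X)-c_1(N)$, and $\varsigma_a$ has weight $1$. So on both sides $\nabla_{z\partial_z}+\nabla_{\mathcal E}=z\partial_z+\mathcal E+\mu$. This operator commutes with $\Psi$, because $\Psi$ has weight $0$. Hence $\Psi$ preserves $\nabla_{z\partial_z}$ as well. It preserves the pairings because it is unitary.

Finally, at $z=Q=\ttau=0$ we have $\Psi(\phi_i)=(\partial_{\ttau^i}\varsigma_a)_a\cup\Psi(1)$. The class $\Psi(1)=(c_av_a(0))_a$ is invertible. So the Jacobian matrix is invertible when $\{\phi_i\}$ is a basis. \qed

\appendix
\section{Proof of Theorem \ref{thm:loc}}\label{app}

Put $G=GL_l$, and let $T_G\subset G$ be the diagonal torus. The stabilizer in $G\times T$ of a geometric point of $P$ meets $G$ in a finite group scheme. So either it is finite, or its reduced identity component is a one-dimensional torus that surjects onto $T$. In particular it contains at most one nontrivial torus.

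Only finitely many such tori occur inside $T_G\times T$. After passing to a cover of $T$, each of them is $T_\mu=\{(\mu(t),t)\}$ for a cocharacter $\mu$. Let $P^\mu$ be the derived fixed space of $T_\mu$, with virtual normal bundle $N_\mu$. Let $G_\mu$ be the centralizer of $\mu$. A $T$-action on a vector bundle is locally given by a cocharacter, and so
\[
M^T=\bigsqcup_{[\mu]}[P^\mu/G_\mu],\qquad N^\vir=N_\mu-\mathfrak g/\mathfrak g_\mu,
\]
where $[\mu]$ runs over conjugacy classes.

On the piece $[\mu]$, the map $\epsilon$ is the quotient by $G$ of $P_\mu:=G\times^{G_\mu}P^\mu\to P$. This map is injective on geometric points, by the uniqueness of the torus. To check properness, let $y$ be a point of $P$ over a discrete valuation ring $R$. The stabilizer of $y$ is finite over $T_R$, because $G$ acts properly. A cocharacter fixing the generic point of $y$ is a generic section of this finite map. It extends, since $T_R$ is normal. Thus $\epsilon$ is finite. It need not be an immersion.

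The restriction $\CH_*^{G\times T}(P)\to\CH_*^{T_G\times T}(P)$ is split injective over $\C[\lambda]$ \cite{EG}. So we may compare the two sides of the formula in $\CH_*^{T_G\times T}(P)/(\lambda-1)$. This is a module over the polynomial functions on $\Hom(\Gm,T_G)\otimes\C$. It suffices to compare the two sides after localizing at each point $\zeta$ of this space.

By the concentration theorem \cite{EG2,AKLPR}, the localized group equals that of the fixed locus of the smallest subtorus whose complexified cocharacter lattice contains $(\zeta,1)$. It therefore vanishes unless $\zeta$ is one of the cocharacters $\mu$. Fix such a $\mu$, and use it as the representative of its class.

The virtual localization formula holds for quasi-smooth algebraic spaces over any field \cite{GP,AKLPR}. Apply it to $T_\mu$ acting on the Borel constructions of $P$ for $T_G$. In the localization at $\mu$ it gives
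\begin{equation}\label{eq:GP}
[P]^\vir=i_*\bigl([P^\mu]^\vir/e(N_\mu)\bigr).
\end{equation}

Now consider the right side of the formula in Theorem \ref{thm:loc}. If $\mu'$ is not conjugate to $\mu$, then $P_{\mu'}$ has no $T_\mu$-fixed points, by the uniqueness of the torus. Its contribution vanishes at $\mu$. For the same reason, the $T_\mu$-fixed points of $P_\mu$ are those of the fibre $P^\mu$ over the base point of $G/G_\mu$. This fibre is regularly embedded, with normal bundle $\mathfrak g/\mathfrak g_\mu$.

The contribution of $[\mu]$ is pushed forward from a class on $P_\mu$ whose restriction to that fibre is
\[
e(\mathfrak g/\mathfrak g_\mu)\,[P^\mu]^\vir/e(N_\mu).
\]
By concentration and the self-intersection formula, this class equals at $\mu$ the pushforward of its restriction divided by $e(\mathfrak g/\mathfrak g_\mu)$. Its image in $P$ is the right side of \eqref{eq:GP}. \qed

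\end{document}
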